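\documentclass[a4paper,twocolumn,prl,nofootinbib]{revtex4}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bra}[1]{\langle #1 |}
\newcommand{\ket}[1]{| #1 \rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Repeated probes and the exact threshold\\ between cloning and learning quantum states}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine when the ability to clone an arbitrary family of quantum states implies the ability to learn it. If $n$ copies can be turned into $2n$ with squared fidelity above $8/9$, or with trace distance below $1/4$, then $O(n)$ copies suffice to estimate the state with infidelity $O(1/n)$. The constants depend on the margin but not on the family or on the dimension. Both thresholds are exact: past them, some families can be doubled although learning them takes arbitrarily many copies. A dimension-free robust form of the no-cloning theorem follows.
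\end{abstract}

\maketitle

An unknown quantum state cannot be copied \cite{noclone}. When the state is known to belong to a given family, and several copies of it are supplied, approximate copying may become possible. The obvious method is to learn the state, that is, to extract a classical description by a measurement, and then to prepare new copies from the description. For error-free cloning this method loses nothing, because the members of an exactly clonable family are pairwise identical or orthogonal \cite{BCFJS}. Once errors are allowed, a machine might produce good copies of a state about which no measurement can say anything useful.

Whether this happens has been decided in special cases. For the family of all pure states, cloning and learning both take a number of copies proportional to the dimension \cite{Werner,BM}. Each output of a symmetric cloner approaches that of a measure-and-prepare scheme as the number of outputs grows, but the known rates depend on the dimension \cite{asympt}. Computational versions of the question matter in cryptography \cite{crypto}. Bansal, Caro and Mahajan \cite{BCM} ask how the two sample complexities compare for structured families, and show that they have the same order for stabilizer states. For probability distributions the task is called sample amplification \cite{AGSV}. There a separation is known: on $q$ letters, $O(\sqrt q)$ samples suffice to counterfeit one more, whereas learning takes of order $q$. To our knowledge, no dimension-free implication from cloning to learning has been established for general families, whether pure, mixed or classical. We prove such an implication and locate the error at which it fails.

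An example shows what must be overcome. Fix a finitely supported probability $\mu$ on the positive integers. To a unit vector $\varphi\in\mathbb{C}^q$ associate a state with a fluctuating number of particles,
\begin{equation}\label{eq:ex}
\ket{\mu,\varphi}=\bigoplus_{N\geq 1}\sqrt{\mu(N)}\;\ket{\varphi}^{\otimes N}.
\end{equation}
The vectors $\ket{\mu,\varphi}^{\otimes n}$ have the same scalar products, as $\varphi$ varies, as the vectors $\ket{\mu^{*n},\varphi}$, where $*$ denotes convolution. A partial isometry $U_n$ independent of $\varphi$ therefore maps the former to the latter. Any channel having $U_m^\dagger U_n$ among its Kraus operators turns $n$ copies into $m$, with root fidelity at least
\begin{equation}\label{eq:bc}
\sum_N\sqrt{\mu^{*n}(N)\,\mu^{*m}(N)} .
\end{equation}
If $\mu$ is uniform on $\{1,2\}$ and $m=n+1$, this tends to $1$ with $n$, whatever $q$ is. The extra copy is paid for by the number fluctuations. Yet for $q\gg n$ almost nothing can be learned about $\varphi$. We shall see that, with a suitable $\mu$, this trick is the best way to double any unlearnable family.

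The general setting is the following. States are density matrices on a space $\cH$ of arbitrary finite dimension, and $\|\cdot\|_p$ are the Schatten norms. We use the root fidelity $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$, the Bures distance $d=\sqrt{2-2F}$ and the trace distance $D(\rho,\sigma)=\frac12\|\rho-\sigma\|_1$. We call $\Tr\sqrt\rho\sqrt\sigma$ the overlap of $\rho$ and $\sigma$. It lies between $0$ and $F(\rho,\sigma)$. An ensemble is a finite list of states $\rho_\alpha$ with probabilities $\pi_\alpha>0$. Its learning score is
\begin{equation}\label{eq:score}
f=\sup\sum_{\alpha,y}\pi_\alpha\Tr(\rho_\alpha M_y)\,\Tr\big(\sqrt{\rho_\alpha}\sqrt{\sigma_y}\big),
\end{equation}
the supremum being over measurements $(M_y)$ on one copy and guessed states $\sigma_y$. For an integer $k\geq2$ put
\[
F_k=\frac{2\sqrt k}{k+1},\qquad D_k=\max_{0\leq u\leq1}\,(u-u^k),
\]
so that $F_2^2=8/9$ and $D_2=1/4$.\\

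Our results are the following.\\
$i)$ For every ensemble and every channel $\Lambda$ from $\cH$ to $\cH^{\otimes k}$, with $C_k=8k^2\,2^{k/2}$,
\begin{align}
\sum_\alpha\pi_\alpha F\big(\Lambda(\rho_\alpha),\rho_\alpha^{\otimes k}\big)&\leq F_k+C_kf^{1/4},\label{eq:mainF}\\
\sum_\alpha\pi_\alpha D\big(\Lambda(\rho_\alpha),\rho_\alpha^{\otimes k}\big)&\geq D_k-C_kf^{1/8}.\label{eq:mainD}
\end{align}
$ii)$ Let $\cF$ be any family of states and let $\gamma>0$. Suppose that a channel turns $n$ copies into $kn$, either with $F\geq F_k+\gamma$ for all $\rho\in\cF$, or with $D\leq D_k-\gamma$ for all $\rho\in\cF$. Then, for $0<\delta\leq1/2$, a measurement on at most $Cn\log^3(1/\delta)$ copies of any $\rho\in\cF$ returns a state $\hat\rho\in\cF$ such that $d(\rho,\hat\rho)^2\leq C/n$ with probability at least $1-\delta$. The constant $C$ depends only on $k$ and $\gamma$.\\
$iii)$ Suppose that $d(\Lambda(\rho),\rho\otimes\rho)\leq\varepsilon$ for all $\rho\in\cF$, where $\varepsilon>0$. Then a measurement on a \emph{single} copy estimates every $\rho\in\cF$ with root mean square Bures error at most $C\varepsilon^{1/4}$, with $C$ universal. Conversely, an estimate with root mean square error $\varepsilon$ gives a cloner with error $\sqrt2\,\varepsilon$.\\
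$iv)$ The thresholds are exact. For all integers $n<m$ and $T$, and all $\eta>0$, there is a family of pure states whose $n$ copies can be turned into $m$ with $F\geq 2\sqrt{nm}/(n+m)-\eta$, and a prior on it for which every estimate from $T$ copies has average $F$ at most $\eta$. There is also a finite family of commuting states with these properties, for which moreover $D\leq\max_u(u^n-u^m)+\eta$.\\

The argument loosely resembles the analysis of repeated non-demolition measurements by Bauer and Bernard \cite{BB}. They follow the posterior weight of a pointer $\alpha$ as independent probes are read. Bayes' rule can leave these weights unchanged only when all surviving pointers give the probes the same statistics, and this forces the collapse. We let $\alpha$ label the unknown state and use its copies as probes.

For classical states, the following heuristic explains the constants. A cloner has no new information, so it cannot appreciably raise the posterior weight of the true $\alpha$. With $k$ true copies, one can start from the most favorable of the $k$ single-copy posteriors. Unless this posterior has already collapsed onto states resembling $\rho_\alpha$, another probe raises it much further. Measured in quantiles, the cloner thus offers at best one uniform variable, whereas the target exceeds the maximum of $k$ of them. The fidelity and the distance between these two laws are $F_k$ and $D_k$.

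The proof has to do without a joint law for the posteriors. We describe them by pairs of eigenvalues, following Nussbaum and Szko{\l}a \cite{NS}. Our learner is a variant of the pretty good measurement \cite{PGM}, preceded by a spectral pinching \cite{Hayashi}. The passage from priors to the worst case by minimax is that of \cite{HW}, recently used for shadow tomography \cite{shadow}. The measure $\mu$ in $iv)$ is spread over many scales, as in entanglement embezzlement \cite{vDH}.\\

We begin the proof of $i)$ by decomposing each state according to its posterior weight. Let $S=\sum_\alpha\pi_\alpha\rho_\alpha$ and $R=\Lambda(S)$. For $w\in\mathbb Z$, let $\Pi_w$ be the spectral projector of $S$ on $(e^{w-1},e^w]$. Inverses are taken on supports, and $\langle X,Y\rangle=\Tr X^\dagger Y$.

Fix $\alpha$, and omit it from the notation when no confusion can arise. Write $\rho=\sum_i\lambda_i\ket i\bra i$ with orthonormal $\ket i$ and $\lambda_i>0$. Let $t_i$ be the integer such that $e^{t_i-1}<\pi\lambda_i\leq e^{t_i}$. Define
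\[
A_v=\sum_i\sqrt{\lambda_i}\;\Pi_{t_i-v}\ket i\bra i,\qquad L_v=\sum_{v'\leq v}A_{v'} .
\]
One may think of $A_v$ as the part of $\sqrt\rho$ on which $\alpha$ has posterior weight about $e^v$. Only finitely many $A_v$ are nonzero. They are mutually orthogonal and their sum is $\sqrt\rho$. Thus $u_v=\|L_v\|_2^2$ is nondecreasing and goes from $0$ to $1$.

Put $\varrho=\rho^{\otimes k}$. The corresponding decomposition of $\sqrt\varrho$, according to the largest of the $k$ weights, has terms
\begin{align*}
\Xi_v&=L_v^{\otimes k}-L_{v-1}^{\otimes k}=\sum_{j=1}^kX_{vj},\\
X_{vj}&=L_{v-1}^{\otimes(j-1)}\otimes A_v\otimes L_v^{\otimes(k-j)} .
\end{align*}
Since $\langle L_v,L_{v'}\rangle=u_{\min(v,v')}$, the $\Xi_v$ are mutually orthogonal and $\|\Xi_v\|_2^2=u_v^k-u_{v-1}^k$.

The first step expresses that the cloner does not raise the weight. Group the terms of $\sqrt\pi\,S^{-1/2}A_v$ by the value $t$ of $t_i$. The resulting blocks have mutually orthogonal domains and mutually orthogonal ranges. Each has operator norm at most $e^{-(t-v-1)/2}e^{t/2}=e^{(v+1)/2}$. Summing over $v\leq s$ gives $\sqrt\pi\,\|S^{-1/2}L_s\|_\infty\leq5e^{s/2}$, that is, $\pi L_sL_s^\dagger\leq25e^sS$. Let $\tau_s=\Lambda(L_sL_s^\dagger)$. As the square root is operator monotone,
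\begin{equation}\label{eq:dom}
\sqrt{\tau_s}\leq5\,(e^s/\pi)^{1/2}\sqrt R,\qquad\Tr\tau_s=u_s .
\end{equation}
Introduce the nonnegative numbers
\[
x_{vj}=(e^v/\pi)^{1/2}\Tr\big(\sqrt R\,X_{vj}\varrho^{-1/2}X_{vj}^\dagger\big),
\]
and let $x=x_\alpha$ be their sum over $v$ and $j$. Apply H\"older's inequality with exponents $4,2,4$ to the factorization
\[
\sqrt{\tau_s}\,X_{vj}=\tau_s^{1/4}\cdot\big(\tau_s^{1/4}X_{vj}\varrho^{-1/4}\big)\cdot\varrho^{1/4}.
\]
Together with (\ref{eq:dom}) it gives
\[
\|\sqrt{\tau_s}\,X_{vj}\|_1\leq u_s^{1/4}\,e^{-(v-s)/4}\sqrt{5x_{vj}} .
\]
Since $5/(1-e^{-1/2})<16$, the Cauchy--Schwarz inequality yields, for every $s$,
\begin{equation}\label{eq:tri}
\sum_{v\geq s}\|\sqrt{\tau_s}\,\Xi_v\|_1\leq4\,u_s^{1/4}\sqrt{kx} .
\end{equation}
So when $x$ is small, the part of the input with weights up to $e^s$ cannot produce the part of the target with weights from $e^s$ upwards.

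The second step is the counterpart of the collapse argument. It shows that $x$ is small unless the state can be learned:
\begin{equation}\label{eq:collapse}
\sum_\alpha\pi_\alpha x_\alpha\leq k\,2^k\sqrt f .
\end{equation}
Set $a_{\alpha v}=A_v\rho^{-1/2}A_v^\dagger$ and $b_{\alpha v}=L_v\rho^{-1/2}L_v^\dagger$. The left side of (\ref{eq:collapse}) equals $\sum_j\Tr\sqrt R\,G_j$, where
\[
G_j=\sum_{\alpha,v}(\pi_\alpha e^v)^{1/2}\;b_{\alpha,v-1}^{\otimes(j-1)}\otimes a_{\alpha v}\otimes b_{\alpha v}^{\otimes(k-j)} .
\]
As $\|\sqrt R\|_2=1$, it suffices to show that $\Tr G_j^2\leq4^kf$.

Consider the factors $b$. Each has the form $b=\sum_i\sqrt{\lambda_i}\,Q_i\ket i\bra iQ_i$, where $Q_i=\sum_{w\geq t_i-v}\Pi_w$. Let $b'$ be another such factor, built from a state $\rho'$ of the ensemble. All the projectors $Q$ are nested, so the product $Q_iQ'_{i'}$ equals $Q_i$ or $Q'_{i'}$. Therefore
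\begin{align}
\Tr bb'&=\sum_{i,i'}\sqrt{\lambda_i\lambda'_{i'}}\;|\bra iQ_iQ'_{i'}\ket{i'}|^2\nonumber\\
&\leq\Tr b\sqrt{\rho'}+\Tr\sqrt\rho\,b' .\label{eq:bb}
\end{align}
Taking $b'=b$ gives $\|b\|_2^2\leq2\|b\|_2$, so that $\|b\|_2\leq2$.

The factors $a$ define a measurement. Let
\[
B_{\alpha vw}=\sum_{i:\;t_i=v+w}\pi_\alpha\lambda_i\,\Pi_w\ket i\bra i\Pi_w .
\]
We have $\sum_vB_{\alpha vw}=\pi_\alpha\Pi_w\rho_\alpha\Pi_w$, and a further sum over $\alpha$ gives $S\Pi_w\leq e^w\Pi_w$. Hence the positive operators
\[
M_{\alpha v}=\sum_we^{-w}B_{\alpha vw}
\]
add up to at most the identity, and one extra outcome completes them to a measurement. When $t_i=v+w$ we have $e^v<e\,\pi_\alpha\lambda_ie^{-w}$, so
\[
(\pi_\alpha e^v)^{1/2}a_{\alpha v}\leq\sqrt e\,\sum_we^{-w/2}B_{\alpha vw}.
\]
Now expand $\Tr G_j^2$ as a sum over $(\alpha,v)$ and $(\beta,v')$. The $j$th tensor factor, together with the scalar coefficients, contributes at most $e\,P(\alpha v,\beta v')$, where
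\[
P(\alpha v,\beta v')=\sum_we^{-w}\Tr B_{\alpha vw}B_{\beta v'w} .
\]
This kernel is nonnegative and symmetric, and
\[
\sum_vP(\alpha v,\beta v')=\pi_\alpha\Tr\rho_\alpha M_{\beta v'} .
\]
Of the other $k-1$ tensor factors, single out one. It contributes $\Tr b_{\alpha,v-\kappa}b_{\beta,v'-\kappa}$, with a fixed $\kappa\in\{0,1\}$, and we bound it by (\ref{eq:bb}). Each of the remaining ones contributes at most $4$. By the symmetry of $P$,
\begin{multline*}
\Tr G_j^2\leq2e\,4^{k-2}\sum_{\alpha,\beta,v'}\pi_\alpha\Tr(\rho_\alpha M_{\beta v'})\\
\times\Tr(\sqrt{\rho_\alpha}\,b_{\beta,v'-\kappa}).
\end{multline*}
On outcome $(\beta,v')$, guess the state $b^2/\|b\|_2^2$ with $b=b_{\beta,v'-\kappa}$, or any state if $b=0$. Since $\|b\|_2\leq2$, the last sum is at most twice the score of this strategy, hence at most $2f$. We obtain $\Tr G_j^2\leq e\,4^{k-1}f\leq4^kf$, which proves (\ref{eq:collapse}).

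The third step converts (\ref{eq:tri}) into a bound on the fidelity. Fix $\alpha$ again. Let $V_1,V_2,\ldots$ be Kraus operators of $\Lambda$, and let $W(X)$ be the block row $(V_1X,V_2X,\ldots)$. The map $W$ preserves scalar products, and $W(X)W(X)^\dagger=\Lambda(XX^\dagger)$. In particular $F(\Lambda(\rho),\varrho)=\|\sqrt\varrho\,W(\sqrt\rho)\|_1$. We may thus choose a contraction $U$ such that the form $\Phi(Y,X)=\Tr Y^\dagger W(X)U$ satisfies $\Phi(\sqrt\varrho,\sqrt\rho)=F(\Lambda(\rho),\varrho)$. For all $X$ and $Y$,
\begin{equation}\label{eq:form}
|\Phi(Y,X)|\leq\big\|\Lambda(XX^\dagger)^{1/2}Y\big\|_1\leq\|X\|_2\|Y\|_2 .
\end{equation}

Let $g(u)=\sqrt{k\,u^{k-1}}$, whose integral over $[0,1]$ is $F_k$. Restrict $s$ and $v$ to the finite range from the first index with $u_v>0$ to the first with $u_v=1$, and put
\[
\Delta_s=g(u_s)-g(u_{s-1}),\qquad Z_s=\sum_{v\geq s}\frac{\Xi_v}{g(u_v)} .
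\]
Because $\sum_{s\leq v}\Delta_s=g(u_v)$, we have $\sum_s\Delta_sZ_s=\sqrt\varrho$. Hence
\begin{multline}\label{eq:split}
F(\Lambda(\rho),\varrho)=\sum_s\Delta_s\Phi(Z_s,\sqrt\rho-L_s)\\
+\sum_s\Delta_s\Phi(Z_s,L_s).
\end{multline}
Orthogonality and the monotonicity of $g$ give
\begin{align*}
\sum_s\Delta_s\|Z_s\|_2^2&=\sum_v\frac{u_v^k-u_{v-1}^k}{g(u_v)}\\
&\leq\int_0^1\frac{k\,u^{k-1}}{g(u)}\,du=F_k,\\
\sum_s\Delta_s\|\sqrt\rho-L_s\|_2^2&=\sum_s\Delta_s(1-u_s)\\
&\leq\int_0^1(1-u)\,dg(u)=F_k .
\end{align*}
By (\ref{eq:form}) and Cauchy--Schwarz, the first sum in (\ref{eq:split}) has modulus at most $F_k$. For the second, the inequality $1-y^{2(k-1)}\leq2(k-1)(1-y)$, with $y=(u_{s-1}/u_s)^{1/4}$, reads
\[
\frac{\Delta_s}{g(u_s)}\,u_s^{1/4}\leq2(k-1)\big(u_s^{1/4}-u_{s-1}^{1/4}\big).
\]
The right side telescopes. By (\ref{eq:form}) and (\ref{eq:tri}), the second sum in (\ref{eq:split}) therefore has modulus at most $8(k-1)\sqrt{kx}$. Averaging over $\alpha$ and using (\ref{eq:collapse}) and Jensen's inequality gives (\ref{eq:mainF}).

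For the trace distance one cut is enough. Let $u_*\in(0,1)$ maximize $u-u^k$, and choose $s$ with $u_{s-1}<u_*\leq u_s$. Put $Y=\sum_{v\geq s}\Xi_v$ and $\zeta=2(kx)^{1/4}$. By (\ref{eq:tri}),
\[
\Tr\sqrt{YY^\dagger}\sqrt{\tau_s}\leq\|\sqrt{\tau_s}\,Y\|_1\leq\zeta^2 .
\]
Let $E$ be the projector on the positive part of $YY^\dagger-\tau_s$. The Powers--St{\o}rmer inequality \cite{PS} gives
\[
\|(1-E)Y\|_2^2+\|E\,W(L_s)\|_2^2\leq\zeta^2 .
\]
As $\langle Y,\sqrt\varrho\rangle=\|Y\|_2^2=1-u_{s-1}^k$, we find
\[
\Tr E\varrho\geq2\operatorname{Re}\langle Y,E\sqrt\varrho\rangle-\|Y\|_2^2\geq1-u_*^k-2\zeta .
\]
The same computation, with $W(L_s)$, $W(\sqrt\rho)$ and $1-E$ in place of $Y$, $\sqrt\varrho$ and $E$, gives $\Tr(1-E)\Lambda(\rho)\geq u_*-2\zeta$. Thus $D(\Lambda(\rho),\varrho)\geq D_k-8(kx)^{1/4}$. Averaging proves (\ref{eq:mainD}) and completes the proof of $i)$.\\

To obtain $ii)$, we apply $i)$ to the states $\rho^{\otimes n}$ with $\rho\in\cF$. Put $c=\frac14(\gamma/C_k)^8$. Every ensemble of these states has score at least $4c$. Restrict the true states and the guesses to sufficiently fine finite nets. The payoff in (\ref{eq:score}) is then bilinear in the prior and the measurement, which range over compact convex sets. The minimax theorem and uniform continuity give one measurement on $n$ copies whose guess $\sigma$ has mean overlap at least $2c$ with $\rho^{\otimes n}$, for every $\rho\in\cF$. This overlap is at least $c$ with probability at least $c$.

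We replace $\sigma$ by a short list of members of $\cF$. Among the $\rho'\in\cF$ whose $n$th tensor power has overlap at least $c$ with $\sigma$, take a maximal set whose $n$th powers have pairwise overlaps at most $c^2/2$. For $\ell$ such states, pair $\sqrt\sigma$ with the sum of the square roots of their $n$th powers. This gives $\ell^2c^2\leq\ell+\ell^2c^2/2$, so the list has at most $2/c^2$ entries. If $\rho^{\otimes n}$ has overlap at least $c$ with $\sigma$, maximality provides an entry $\rho'$ with $(\Tr\sqrt\rho\sqrt{\rho'})^n>c^2/2$. For this entry,
\[
d(\rho,\rho')^2\leq-2\log F(\rho,\rho')\leq r^2,\qquad r^2=\frac2n\log\frac2{c^2} .
\]
Repeat the measurement $\lceil c^{-1}\log(2/\delta)\rceil$ times and merge the lists. The merged list has at most $J=O(\log(1/\delta))$ entries. With probability at least $1-\delta/2$, one of them is within $r$ of $\rho$.

A standard tournament now selects an entry. For each pair of entries at distance at least $3r$, use a measurement that attains their fidelity \cite{FC}. The Hellinger balls of radius $r$ around the two outcome laws are convex and at distance at least $r$. Hence they can be distinguished, from $N$ fresh copies, with error at most $e^{-Nr^2/2}$ \cite{LC}. Take $N=\lceil2r^{-2}\log(2J/\delta)\rceil$ and return an undefeated entry, or any member of $\cF$ if there is none. Measurements contract $d$, so a fixed entry within $r$ of $\rho$ wins all its matches with probability at least $1-\delta/2$. In that case every undefeated entry is within $4r$ of $\rho$. The tournament uses at most $J^2N=O(n\log^3(1/\delta))$ copies, and $ii)$ follows.

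For $iii)$ we may assume that $\varepsilon$ is smaller than a universal constant. Let $n=\lceil\varepsilon^{-1/2}\rceil$. The channel $\Lambda^{\otimes n}$ doubles $n$ copies with $F\geq1-n\varepsilon^2/2\geq0.95>F_2$. By $ii)$ with $\delta=1/n$, some $N=O(n\log^3n)$ copies give an estimate with $\E\,d^2=O(1/n)$.

Starting from one copy, apply $\Lambda$ a total of $N-1$ times, each time to one of the registers already produced. By contractivity and the triangle inequality, the result is within Bures distance $N\varepsilon$ of $\rho^{\otimes N}$. Feed it to the estimator. The square root of the law of $\hat\rho$ changes by at most $N\varepsilon$ in $L^2$. Since $d\leq\sqrt2$, the root mean square error is
\[
O(n^{-1/2}+N\varepsilon)=O(\varepsilon^{1/4}).
\]
For the converse, prepare two copies of $\hat\rho$. By concavity the root fidelity is at least $\E\,F(\rho,\hat\rho)^2\geq1-\E\,d(\rho,\hat\rho)^2$, which is the claim.\\

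For $iv)$ we return to the states (\ref{eq:ex}). Let $K$ be a large integer, let $\nu_\ell$ be uniform on $\{1,\ldots,K^\ell\}$, and take
\[
\mu=\frac1K\sum_{\ell=1}^K\nu_\ell .
\]
A sample of $\mu$ is obtained by drawing $\xi$ uniformly in $[0,1]$ and then sampling $\nu_{\lceil K\xi\rceil}$. Among $j$ independent samples, the largest index $\ell$ is attained only once, except with probability at most $j^2/K$. The other samples then add up to at most $jK^{\ell-1}$, and such a shift moves $\nu_\ell$ by at most $j/K$ in total variation. Thus $\mu^{*j}$ is within $(j^2+j)/K$ of the law obtained by sampling $\nu_{\lceil K\xi\rceil}$ with $\xi$ of density $ju^{j-1}$. By data processing, as $K\to\infty$,
\begin{align*}
F(\mu^{*n},\mu^{*m})&\geq\int_0^1\sqrt{nm\,u^{n+m-2}}\,du-o(1)\\
&=\frac{2\sqrt{nm}}{n+m}-o(1),\\
D(\mu^{*n},\mu^{*m})&\leq\max_u\,(u^n-u^m)+o(1).
\end{align*}
With (\ref{eq:bc}), this gives the required cloner for a large enough $K$, which we now fix.

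Choose $\varphi$ uniformly on the unit sphere of $\mathbb C^q$. Measuring $N$ and keeping one particle sends $\ket{\mu,\varphi}$ to $\ket\varphi$. So an estimate of the former yields an estimate of the latter with no smaller fidelity. The latter fidelity does not depend on the phase of $\varphi$. Averaged over this phase, $T$ copies of (\ref{eq:ex}) amount to a random number of copies of $\varphi$, at most $T'=TK^K$. The best average squared fidelity from $T'$ copies is $(T'+1)/(T'+q)$ \cite{BM}, which tends to $0$ as $q\to\infty$.

For the commuting family, let the unknown be a uniformly random map $h$ from $\{1,\ldots,q\}$ to itself. A particle is a pair $(z,h(z))$ with $z$ uniform. A copy is a list of $N$ independent particles, with $N$ of law $\mu$. The cloner concatenates its $n$ lists and cuts the result into $m$ lists. Their lengths are drawn from $\mu^{\otimes m}$ conditioned on the observed total; if this total is impossible, the output is arbitrary. The cutting would produce exactly $m$ copies if the total had law $\mu^{*m}$. The two bounds above therefore apply to this cloner.

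On the other hand, $T$ copies reveal $h$ at no more than $T'$ points. Let $p$ be the law of the first particle under the estimate. The root fidelity of the estimate is at most $\sum_z\sqrt{p(z,h(z))/q}$. By Cauchy--Schwarz, the revealed points contribute at most $\sqrt{T'/q}$. At the other points $h(z)$ is still uniform, so they contribute at most $1/\sqrt q$ on average. Taking $q$ large proves $iv)$.\\

We close with the case in which $n$ copies are turned into $n+j$, for $1\leq j\leq n$, with Bures error at most $\varepsilon$. Applying such a machine $\lceil n/j\rceil$ times, and discarding any surplus, doubles the sample with error at most $\lceil n/j\rceil\varepsilon$. Since $\sqrt{2-2F_2}>1/3$, the conclusion of $ii)$ holds with a universal constant whenever $\varepsilon\leq j/(6n)$. For $m=n+j$, the squared error in $iv)$ is at most
\[
\frac{2(\sqrt m-\sqrt n)^2}{n+m}+2\eta\leq\frac{j^2}{4n^2}+2\eta .
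\]
So no bound on the cost of learning is possible when $\varepsilon>j/(2n)$. The critical error is thus of order $j/n$ throughout this range, although we have its exact value only when the number of copies is multiplied by an integer. In particular, at any fixed positive error, producing one extra copy can be arbitrarily easier than learning, even for pure states.

\end{document}
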